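\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sC}{\mathcal C}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sX}{\mathcal X}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Newt}{Newt}

\title[Archimedean independence and analytic duality]{Archimedean valuative independence and analytic Fock--Goncharov duality}
\author{Claude}
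\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fock--Goncharov conjecture predicts a basis of regular functions on a cluster variety, indexed by the tropical points of the mirror. It usually fails, and theta functions are in general only infinite series. We prove a holomorphic form of the conjecture for every exchange matrix. The domains of convergence in the charts of the scattering diagram glue to a connected complex manifold, and the theta functions, polynomial or not, form a Schauder basis for its holomorphic functions. The main tool is an archimedean counterpart of valuative independence: up to a subexponential factor, the sup norm of $\sum c_m\vt_m$ equals that of its largest term. The arguments apply to convergent positive scattering diagrams beyond the cluster setting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

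\subsection{The Archimedean Independence Theorem and the Analytic Basis Theorem}

Fock and Goncharov \cite{FG} conjectured that the integral tropical points of the mirror of a cluster variety $U$ index a basis of functions on $U$ with non-negative structure constants. Gross, Hacking and Keel showed that this is usually false, because $U$ has too few functions \cite{GHK3}. Gross, Hacking, Keel and Kontsevich \cite{GHKK} then constructed a \emph{theta function} $\vt_m$ for each tropical point $m$. They proved the conjecture under hypotheses saying that $U$ is close to affine. Without such hypotheses the $\vt_m$ are formal series. This leaves a basic question: on what space are they functions, and of which algebra are they a basis?

We answer this question in the complex analytic category. Let $U$ be a cluster variety of $\sA$-type with frozen variables inverted, whose extended exchange matrix is skew-symmetrizable and of full rank. Principal coefficients give such a $U$ for every exchange matrix. Let $T$ be the initial torus, with character lattice $M$ of rank $d$. The seed identifies $M$ with the integral tropical points of the mirror.

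Each generic basepoint $p\in M_\R$ gives a formal chart, in which $\vt_m$ is a Laurent series $\vt_{m,p}$ with non-negative coefficients. The cluster tori are among these charts. Let $U_p^\circ\subset T$ be the open set on which all the $\vt_{m,p}$ converge and have differentials of rank $d$. We glue the sets $U_p^\circ$ along the local biholomorphisms that match the theta functions. These include the wall-crossing transformations. We call the result the \textbf{scattering manifold} $V$ (see \S\ref{sub:V}).

Let $D\subset U(\R_{>0})$ be the interior of the set where all theta functions converge in the initial cluster. This is the domain of convergence of the finitely many series defining the Donaldson--Thomas transformation.

\begin{thm}\label{thm:main}
For every $U$ as above, $D$ is nonempty and the following hold.
\begin{enumerate}
\item \textup{(Archimedean Independence)} Fix $\xi\in D$. The limit $\ell(m)=\lim_k\frac1k\log\vt_{km}(\xi)$ exists, and $\vt_m(\xi)=e^{\ell(m)+o(|m|)}$. Let $K$ be the set of complex points of the algebra of theta functions at which $|\vt_m|\le\vt_m(\xi)$ for all $m$. Then
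\[
\sup_m|c_m|e^{\ell(m)}\ \le\ \max_K\Big|\sum_mc_m\vt_m\Big|\ \le\ \sum_m|c_m|\,\vt_m(\xi)
\]
whenever the last sum is finite.
\item \textup{(Analytic Basis)} $V$ is a connected complex manifold of dimension $d$ with a nowhere vanishing holomorphic volume form, and it does not depend on the seed. Every holomorphic function on $V$ has a unique expansion
\[
f=\sum_{m\in M}c_m\vt_m
\]
converging absolutely and locally uniformly. The series that occur are exactly those with $\sum_m|c_m|\vt_m(\xi)<\infty$ for all $\xi\in D$.
\end{enumerate}
\end{thm}

The manifold $V$ contains the whole domain of convergence in every cluster torus, and every mutable cluster variable has zeros on it. Where the variables of a cluster do not vanish, they present $V$ as an unramified domain over that cluster torus (Proposition \ref{prop:cluster}). The cluster modular group acts on $V$ and permutes the basis.

We prove the inequalities and the basis property for a larger class of positive scattering diagrams (Theorems \ref{thm:indep} and \ref{thm:basis}). This class includes the diagrams of $\sX$-type.

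Part (1) is an archimedean counterpart of the Valuative Independence Theorem of Cheung, Magee, Mandel and Muller \cite[Thm.~1.1]{CMMM}. Their theorem says that theta functions are orthogonal for the non-archimedean norms attached to boundary divisors. Ours says that, for sums over $|m|\le k$, cancellation lowers the sup norm by a factor of at most $e^{o(k)}$. An estimate losing $e^{Ck}$ would give expansions only near infinity. The subexponential loss is what carries them to the edge of the domain of convergence.

When $U=T$, the set $K$ is a compact torus. Then (1) is Cauchy's inequality and (2) is Laurent's theorem. For the Kronecker quiver, the theta functions on the limiting ray are Chebyshev polynomials in one function, and (1) corresponds to Bernstein's estimate for Chebyshev coefficients on an ellipse.

\subsection{Positivity and entire functions}

Fock and Goncharov also asked that the basis consist of the extremal universally positive functions. This holds on $V$.

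\begin{cor}\label{cor:pos}
A holomorphic function on $V$ has non-negative Laurent coefficients in every chart if and only if all its coefficients $c_m$ are non-negative.
\end{cor}

When the algebraic conjecture holds, we obtain a description of all entire functions.

\begin{cor}\label{cor:entire}
Suppose that the theta functions are Laurent polynomials and span a finitely generated $\C$-algebra $A$. Then the holomorphic functions on $\Spec A$ are exactly the series $\sum c_m\vt_m$ with $|c_m|^{1/|m|}\to0$.
\end{cor}

For example, this applies to principal coefficients whenever there is a maximal green sequence \cite[Prop.~0.14 and \S8]{GHKK}.

Theorem \ref{thm:main}(1) also shows that theta functions solve an extremal problem of Chebyshev type. Among all $f$ with $c_m(f)=1$, the function $\vt_m$ has the least sup norm on $K$, up to a factor $e^{o(|m|)}$.

\subsection{Some further details and discussion}

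One cannot use all the complex points of the cluster variety. In the generic counterexamples of \cite{GHK3}, the symplectic leaves of the $\sX$-variety are complements of a point in a compact surface, so their holomorphic functions are constant.

We leave two geometric questions open. We do not show that $V$ is a Stein space minus a subset of codimension two. We also do not show that the map from $V$ to $U$, defined where a cluster does not vanish, is injective or extends outside codimension two.

\subsection{Additional related work}

Gluing a space from the charts of a scattering diagram goes back to Kontsevich and Soibelman \cite{KS1}, who worked over non-archimedean fields. Complex convergence of mirror constructions was proved near cusps of surfaces in \cite[\S7]{GHK1}, and for toric degenerations in \cite{RS}. Analyticity of wall-crossing data is studied in \cite{KS2}. Our subject is the completeness of the theta functions, and convergence enters only as an input (\S\ref{sec:conv}).

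The formal antecedent of Theorem \ref{thm:main}(2) is \cite[\S6]{GHKK}, and that of Corollary \ref{cor:pos} is Mandel's theorem \cite{Man}. From these works we take the principle that the coefficient of $\vt_m$ is visible in a chart based near $m$. Faber series \cite{Fa} are a one-variable model for this principle. The function $\ell$ is modelled on the length pairing of \cite{FG0,FG}. Yang Li \cite{Li1,Li2} applies valuatively independent bases, constructed in general by Blum and Liu \cite{BL}, to Calabi--Yau metrics as the complex structure degenerates. In our estimates the complex structure is fixed and $m\to\infty$.

\subsection{Outline of the paper}

In \S\ref{sec:background} we recall theta functions and introduce weights, which are submultiplicative $\ell^1$-norms on theta series. A weight has a convex length function $\ell$. In \S\ref{sec:length} we show that the chart at $p$ converges at every subgradient of $\ell$ at $p$, which gives archimedean independence. We also show that almost every chart is immersed by the theta functions below this radius. In \S\ref{sec:conv} we prove that cluster diagrams admit weights. In \S\ref{sec:basis} we construct $V$ and prove the basis theorem.

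\section{Scattering diagrams, theta functions, and weights}\label{sec:background}

\subsection{Scattering diagrams}

Fix a lattice $M$ with basis $e_1,\dots,e_d$ and dual lattice $N$. Give $M_\R$ and $N_\R$ the resulting Euclidean norms. Let $T=\operatorname{Hom}(M,\C^*)=(\C^*)^d$, and define $\Log:T\to N_\R$ by $|z^m|=e^{m\cdot\Log z}$. Write $e^\rho$ for the positive real point of $T$ over $\rho\in N_\R$.

Fix linearly independent $u_1,\dots,u_r\in M$. Let $\sC$ be the monoid they generate, graded by $\deg u_i=1$, and put $y_i=z^{u_i}$. We use the connected Reinhardt domains
\[
\Delta(\rho)=\{z\in T:|y_i|<e^{u_i\cdot\rho}\text{ for all }i\},\qquad
\Delta_s=\{z\in T:|y_i|<s\text{ for all }i\}.
\]

A \textbf{wall} $(W,f,v)$ consists of a nonzero $v\in N$, a rational polyhedral cone $W$ spanning $v^\perp$, and a series $f\in1+z^u\N[[z^u]]$ with $0\ne u\in\sC\cap v^\perp$. Crossing it acts by $z^m\mapsto z^mf^{\pm m\cdot v}$. This preserves the form $\Omega=\bigwedge_id\log z^{e_i}$.

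Throughout, $\fD$ is a \textbf{consistent scattering diagram} made of such walls. Thus only finitely many walls are nontrivial through each degree, and the composite of the crossings along a generic path depends only on its endpoints. Positivity is built into our definition of a wall. These are diagrams in the sense of \cite[\S2]{CMMM} with the coefficient variables set to $1$. Nothing is lost in doing so, since the $u_i$ are independent.

Let $\sH_k$ be the set of hyperplanes spanned by the walls that are nontrivial through degree $k$.

\begin{ass}\label{ass}
The size of $\sH_k$ is bounded by a polynomial in $k$.
\end{ass}

We impose this throughout. It is used only in \S\ref{sub:ratio}, and it holds for cluster diagrams.

Call $p\in M_\R$ \textbf{generic} if it lies on no rational hyperplane. For such $p$, let $\sigma_k(p)$ be the component of $M_\R\setminus\bigcup\sH_k$ containing $p$. It is an open convex cone.

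\subsection{Broken lines and theta functions}

A \textbf{broken line} is a piecewise linear path $(-\infty,0]\to M_\R$ with finitely many segments. Each segment carries a monomial $cz^n$ and has velocity $-n$. At a wall $(W,f,v)$, the monomial may be replaced by a term of $cz^nf^{|n\cdot v|}$. Summing the final monomials of the broken lines that start with $z^m$ and end at a generic $p$ gives
\[
\vt_{m,p}=z^mF_{m,p}(y),\qquad F_{m,p}\in\N[[y_1,\dots,y_r]],\quad F_{m,p}(0)=1.
\]
In particular $\vt_{0,p}=1$. We write $[z^n]$ for the coefficient of $z^n$.

\begin{lem}\label{lem:basic}
Let $p,p'$ be generic.
\begin{enumerate}
\item The wall-crossing automorphism $E_{p,p'}$ from $p$ to $p'$ takes $\vt_{m,p}$ to $\vt_{m,p'}$. In particular, if $p'\in\sigma_k(p)$, then $F_{m,p}$ and $F_{m,p'}$ agree through degree $k$.
\item If $n$ lies in the closure of $\sigma_k(p)$ and $n-m\in\sC$ has degree at most $k$, then $[z^n]\vt_{m,p}=\delta_{mn}$.
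\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is due to Carl, Pumperla and Siebert \cite{CPS}; see \cite[Lem.~2.2]{CMMM}. In (2), a contributing broken line can bend only on $\sH_k$. Its last segment lies in $p+\R_{\ge0}n\subset\sigma_k(p)$, so it never bends.
\end{proof}

Hence, for fixed $m$ and $n$,
\begin{equation}\label{eq:dual}
[z^n]\vt_{m,p}=\delta_{mn}\quad\text{for all generic $p$ close enough to $n$.}
\end{equation}
A finite product $f$ of theta functions has a formal expansion $\sum_nc_n(f)\vt_n$, which is independent of the basepoint. By \eqref{eq:dual}, $c_n(f)=[z^n]f_p$ for $p$ close to $n$, as in \cite[Prop.~6.4]{GHKK}. So $c_n(f)\ge0$ and $c_{m+m'}(\vt_m\vt_{m'})=1$. In particular,
\begin{equation}\label{eq:submult}
F_{m+m',p}\le F_{m,p}F_{m',p}\quad\text{coefficientwise.}
\end{equation}

\begin{lem}\label{lem:trunc}
Let $a_i$ be $z^{m_i}$ times a sum of some of the terms of $F_{m_i,p}$ of degree at most $k$. If $n\in\sigma_k(p)$, then $c_n(\prod_i\vt_{m_i})\ge[z^n]\prod_ia_i$.
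\end{lem}

\begin{proof}
Compute $c_n$ at a basepoint $p'\in\sigma_k(p)$ close to $n$. By Lemma \ref{lem:basic}(1), the terms of $a_i$ also occur in $\vt_{m_i,p'}$, and all other terms are non-negative.
\end{proof}

The number of factors here may be much larger than $k$. Both arguments of \S\ref{sec:length} rely on this.

\subsection{Weights}\label{sub:weights}

A \textbf{weight} is a function $w:M\to\R_{>0}$ such that
\[
\sum_nc_n(\vt_m\vt_{m'})\,w(n)\le w(m)w(m')\qquad\text{for all }m,m'.
\]
The same inequality then holds for any number of factors. The series $f=\sum c_m\vt_m$ with $\|f\|_w=\sum|c_m|w(m)<\infty$ form a commutative unital Banach algebra $A_w$. Let $K_w$ be its compact space of characters. A point of $K_w$ is an assignment of complex values to the $\vt_m$ that obeys the multiplication rule, $\vt_0=1$, and $|\vt_m|\le w(m)$.

If all the $\vt_{m,p}$ converge at $e^\rho$, then $m\mapsto\vt_{m,p}(e^\rho)$ is a weight, because series of non-negative terms can be rearranged. Finite sums of weights are weights. We say that $\fD$ is \textbf{convergent} if it admits a weight.

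\section{Length functions and the Archimedean Independence Theorem}\label{sec:length}

Fix a weight $w$.

\subsection{The length function of a weight}

\begin{lem}\label{lem:length}
There is a convex, positively homogeneous function $\ell=\ell_w:M_\R\to\R$ with
\[
\ell(m)\le\log w(m)\le\ell(m)+o(|m|)\qquad(m\in M).
\]
\end{lem}

\begin{proof}
The function $\lambda=\log w$ is subadditive, since $c_{m+m'}(\vt_m\vt_{m'})=1$. So $\lambda(m)\le C|m|$ for $m\neq0$, and therefore $|\lambda(m)-\lambda(m')|\le C|m-m'|$. By Fekete's lemma, $\ell(m)=\lim_k\lambda(km)/k$ exists and is at most $\lambda(m)$. It is subadditive, homogeneous and Lipschitz, so it extends to $M_\R$. The functions $x\mapsto\lambda(\lfloor kx\rfloor)/k$ converge to $\ell$ at rational points. By the Lipschitz bound they converge uniformly on the unit ball.
\end{proof}

A \textbf{subgradient} of $\ell$ at $p$ is a $\rho\in N_\R$ with $p\cdot\rho=\ell(p)$ and $m\cdot\rho\le\ell(m)$ for all $m$. Subgradients exist at every point, and they all lie in one bounded set.

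\subsection{Subgradients are points of convergence}

\begin{prop}\label{prop:key}
If $p$ is generic and $\rho$ is a subgradient of $\ell$ at $p$, then $\vt_{m,p}(e^\rho)\le w(m)$ for all $m\in M$.
\end{prop}

\begin{proof}
Fix $k$, and let $a$ be $z^m$ times the part of $F_{m,p}$ of degree at most $k$. Choose $\delta>0$ with $p+\delta\Newt(a)\subset\sigma_k(p)$, where $\Newt(a)$ is the Newton polytope. Let $n_j$ be a lattice point nearest to $jp/\delta$. For large $j$, every exponent of $z^{n_j}a^j$ lies in $\sigma_k(p)$. We have $w(n)\ge e^{\ell(n)}\ge e^{n\cdot\rho}$, so Lemma \ref{lem:trunc} gives
\[
w(n_j)\,w(m)^j\ \ge\ \sum_nc_n(\vt_{n_j}\vt_m^j)\,w(n)\ \ge\ e^{n_j\cdot\rho}\,a(e^\rho)^j.
\]
Since $p\cdot\rho=\ell(p)$, Lemma \ref{lem:length} gives $\log w(n_j)=n_j\cdot\rho+o(j)$. Taking $j$th roots, we get $a(e^\rho)\le w(m)$. Now let $k\to\infty$.
\end{proof}

Subgradients are bounded, so convergence in one chart gives uniform convergence in all of them.

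\begin{cor}\label{cor:uniform}
If $\fD$ is convergent, there are $s_0,C>0$ such that $F_{m,p}(s_0,\dots,s_0)\le e^{C|m|}$ for all $m$ and all generic $p$.
\end{cor}

\subsection{The Archimedean Independence Theorem}

\begin{thm}[Archimedean independence]\label{thm:indep}
For every $f=\sum c_m\vt_m\in A_w$,
\[
\sup_m|c_m|e^{\ell(m)}\ \le\ \max_{K_w}|f|\ \le\ \sum_m|c_m|w(m).
\]
\end{thm}

\begin{proof}
The second inequality is clear. For generic $p$, choose a subgradient $\rho_p$ at $p$. By Proposition \ref{prop:key}, the series $f_p=\sum c_m\vt_{m,p}$ converges absolutely on the torus $\Log^{-1}(\rho_p)$, and each point of this torus defines a point of $K_w$. Cauchy's inequality gives
\[
\big|[z^n]f_p\big|\,e^{n\cdot\rho_p}\le\max_{K_w}|f|.
\]
Let $p\to n$. Then $n\cdot\rho_p=\ell(p)+(n-p)\cdot\rho_p\to\ell(n)$. Also $0\le[z^n]\vt_{m,p}\le w(m)e^{-n\cdot\rho_p}$. So \eqref{eq:dual} and dominated convergence give $[z^n]f_p\to c_n$.
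\end{proof}

\subsection{Monomials as limits of ratios of theta functions}\label{sub:ratio}

Call a generic point $p$ \textbf{$w$-regular} if
\begin{itemize}
\item $\ell$ is differentiable at $p$, and
\item for some $A\ge0$ and all large $k$, the distance from $p$ to $\bigcup\sH_k$ is at least $k^{-A}$.
\end{itemize}
Almost every point is $w$-regular. The first condition holds almost everywhere by convexity, and the second by Assumption \ref{ass} and the Borel--Cantelli lemma.

The next proof uses Cram\'er's device of reading a positive series as a probability law.

\begin{prop}\label{prop:immersion}
Let $p$ be $w$-regular and let $\rho=\nabla\ell(p)$. Then the functions $\vt_{m,p}$ separate the points of $\Delta(\rho)$, and their differentials have rank $d$ at each of them.
\end{prop}

\begin{proof}
We drop $p$ from the notation for $F$. Fix $0<t<t'<1$. We will find $n_k\in M$ such that, for each $m\in M$,
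\begin{equation}\label{eq:ratio}
F_{n_k+m}\to1\quad\text{uniformly on }\{|y_i|\le te^{u_i\cdot\rho}\text{ for all }i\}.
\end{equation}
Then $\vt_{n_k+m,p}/\vt_{n_k,p}\to z^m$ locally uniformly in the interior of this set, together with derivatives. As $t$ is arbitrary, the proposition follows.

Choose $\rho'$ with $u_i\cdot\rho'=u_i\cdot\rho+\log t'$ for all $i$. Let $Y_m$ be the random element of $\sC$ that takes the value $u$ with probability $e^{u\cdot\rho'}[z^u]F_m/F_m(e^{\rho'})$. By Proposition \ref{prop:key},
\begin{equation}\label{eq:moment}
\mathbb E\big[(t')^{-\deg Y_m}\big]=\frac{F_m(e^\rho)}{F_m(e^{\rho'})}\le w(m)e^{-m\cdot\rho}.
\end{equation}
By Jensen's inequality, $|\mathbb EY_m|$ is at most a constant times $\log w(m)-m\cdot\rho$.

Let $m_1,\dots,m_{2d}$ be lattice points nearest to the points $L(p\pm\delta e_i)$. By Lemma \ref{lem:length} and differentiability at $p$, the limit of $(\log w(m_b)-m_b\cdot\rho)/L$ as $L\to\infty$ is $o(\delta)$. Take $\delta$ small and then $L$ large. The means $\mu_b=m_b+\mathbb EY_{m_b}$ then differ from $L(p\pm\delta e_i)$ by a small fraction of $L\delta$, so $Lp$ lies in their convex hull. Fix these choices, and write $p=\sum_b\lambda_b\mu_b$ with $\lambda_b\ge0$.

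For large $k$, put
\[
R=k^{2A+2},\qquad j_b=\lfloor R\lambda_b\rfloor,\qquad f=\prod_b\vt_{m_b}^{j_b}.
\]
Take $j_b$ copies of $m_b+Y_{m_b}$ for each $b$, all independent, and let $S$ be their sum. It has mean $Rp+O(1)$ and variance $O(R)$. By \eqref{eq:moment}, the probability that one of the $Y$'s has degree greater than $k$ is $O(R(t')^k)$, which tends to $0$.

By Chebyshev's inequality and the pigeonhole principle, there is therefore a lattice point $n_k=Rp+O(\sqrt R)$ with
\[
\mathbb P\big(S=n_k\text{ and every $Y$ has degree}\le k\big)\ge cR^{-d/2},
\]
where $c>0$ does not depend on $k$. The open ball of radius $Rk^{-A}=k\sqrt R$ about $Rp$ lies in $\sigma_k(p)$, so $n_k\in\sigma_k(p)$. By Lemma \ref{lem:trunc}, the probability above is at most $c_{n_k}(f)e^{n_k\cdot\rho'}/f_p(e^{\rho'})$. By positivity, $c_{n_k}(f)\vt_{n_k,p}(e^{\rho'})\le f_p(e^{\rho'})$. Together these give
\[
F_{n_k}(e^{\rho'})\le c^{-1}R^{d/2}.
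\]

Now fix $m$. By \eqref{eq:submult}, $F_{n_k+m}(e^{\rho'})=O(R^{d/2})$. For large $k$, all points $n_k+m+u$ with $\deg u\le k$ lie in the ball above. So by Lemma \ref{lem:basic}(2), $F_{n_k+m}-1$ has no terms of degree at most $k$. On the set in \eqref{eq:ratio} it is therefore $O(R^{d/2}(t/t')^k)$, which tends to $0$.
\end{proof}

\section{Seed data and convergence}\label{sec:conv}

\subsection{Seed data}

Following \cite[\S4]{CMMM}, a \textbf{seed datum} is a finite list of pairs $(u_i,v_i)\in M\times(N\setminus0)$ for which the matrix $B=(b_{ij})=(u_j\cdot v_i)$ is skew-symmetrizable. That is, $(b_{ij}/d_i)$ is skew-symmetric for some $d_i\in\Q_{>0}$. Its diagram is the consistent diagram, unique up to equivalence, obtained from the initial walls $(v_i^\perp,1+z^{u_i},v_i)$ by adding outgoing walls. A wall whose function is a series in $z^u$ is \textbf{outgoing} if it does not contain $u$.

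The $u_i$ are independent for $\sA$-type data of full rank and for all $\sX$-type data. If they are dependent, each initial wall is given its own formal coefficient variable. This case arises only in the proof of Lemma \ref{lem:compare}.

For $\gamma\in\N^r$, put $u_\gamma=\sum\gamma_iu_i$ and $v_\gamma^\bullet=\sum\gamma_iv_i/d_i$. We use the following known facts.

\begin{itemize}
\item[(F1)] Each wall has its function in $z^{u_\gamma}$ and its normal along $v_\gamma^\bullet$, for some $\gamma$ \cite[Lem.~4.3]{CMMM}. So Assumption \ref{ass} holds.
\item[(F2)] The diagram of any seed datum is positive \cite[Thm.~4.11]{CMMM}. For principal coefficients and primitive normals, each wall function can be taken to be $(1+z^u)^c$ with $c\in\Z_{>0}$ \cite[Thm.~1.13]{GHKK}.
\item[(F3)] The series $F_{m,p}$ depends only on $B$ and the tuples $(m\cdot v_i)$ and $(p\cdot v_i)$. If the last tuple is not generic, $F_{m,p}$ is a coefficientwise limit of the series for generic tuples \cite[Ex.~4.5 and Thm.~4.9]{CMMM}.
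\item[(F4)] For an acyclic matrix with principal coefficients, all theta functions are Laurent polynomials in the initial cluster \cite[Prop.~0.14]{GHKK}.
\end{itemize}

\subsection{A comparison lemma}

\begin{lem}\label{lem:compare}
Let $\fD$ come from a seed datum whose $u_i$ are independent and whose $v_i$ are part of a basis. Let $\fD'$ be a consistent diagram that agrees with $\fD$ in degree one. Suppose each wall of $\fD'$ has function $(1+z^{u_\gamma})^c$ with $c\in\Z_{>0}$ and primitive normal along $v^\bullet_\gamma$, for some $\gamma$. Then $F^{\fD}_{m,p}\le F^{\fD'}_{m,p}$ coefficientwise.
\end{lem}

\begin{proof}
Appending pairs $(u_\gamma,v)$, with $v$ primitive along $v_\gamma^\bullet$, gives another seed datum. We claim that for each $k$ we can append finitely many pairs of degree at most $k$ so that the resulting diagram $\fD''$, with coefficient variables set to $1$, is equivalent to $\fD'$ through degree $k$. For $k=1$ we append nothing.

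Suppose this has been done for $k-1$, and let $u_\gamma$ have degree $k$. Crossings of degree $k$ are central modulo higher degrees. So by consistency, the coefficients of $z^{u_\gamma}$ in the wall functions of $\fD'$ and $\fD''$ differ by the same constant at all general points of $(v_\gamma^\bullet)^\perp$.

To find this constant, write $\gamma=j\gamma_0$ with $\gamma_0$ primitive, and take a general point of the hyperplane near $u_\gamma$. No outgoing wall of degree at most $k$ in this hyperplane reaches that point. So the two wall functions there are
\[
\prod_{l}(1+z^{lu_{\gamma_0}})^{c_l}\qquad\text{and}\qquad\prod_{l<j}(1+z^{lu_{\gamma_0}})^{c''_l},\qquad c_l\in\N.
\]
They agree below degree $k$, so $c_l=c_l''$ for $l<j$, and the constant is $c_j\ge0$. Appending $c_j$ copies of $(u_\gamma,v)$ for each such $\gamma$ proves the claim.

By (F2), the theta functions of the enlarged datum have non-negative coefficients as series in all the coefficient variables. Setting the appended variables to $0$ gives the theta functions of $\fD$. Setting them to $1$ gives those of $\fD'$ through degree $k$.
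\end{proof}

\subsection{Cluster diagrams are convergent}

We reduce to the acyclic case by bipartite doubling, a standard device in the theory of quivers.

\begin{prop}\label{prop:conv}
The diagram of any seed datum with independent $u_i$ is convergent.
\end{prop}

\begin{proof}
By (F3) and Corollary \ref{cor:uniform}, it suffices to treat one seed datum with the given matrix $B$ whose $v_i$ are part of a basis. Define a matrix $\widetilde B$ on indices $i^+,i^-$ by
\[
\tilde b_{i^+j^-}=\max(b_{ij},0)+\delta_{ij},\qquad
\tilde b_{i^-j^+}=\min(b_{ij},0)-\delta_{ij},\qquad
\tilde b_{i^+j^+}=\tilde b_{i^-j^-}=0.
\]
It is acyclic, and it is skew-symmetrizable with $d_{i^\pm}=d_i$. Let $(u_{i^\pm},v_{i^\pm})$ be its seed datum with principal coefficients, in a lattice $M$, and let $\widetilde\fD$ be the diagram. By (F4), $\widetilde\fD$ is convergent.

Put $u_i=u_{i^+}+u_{i^-}$ and $v_i=v_{i^+}+v_{i^-}$. Then $u_j\cdot v_i=b_{ij}$, so this is a seed datum of the required kind. Let $\fD$ be its diagram.

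Choose $\theta\in M_\R$ with $\theta\cdot v_{i^\pm}=\mp t_i$, where the $t_i>0$ are linearly independent over $\Q$. Let $\fD'$ consist of the walls of $\widetilde\fD$ through $\theta$, each replaced by its tangent cone at $\theta$. This diagram is consistent. By (F1), the class $\gamma$ of each of its walls has $\gamma_{i^+}=\gamma_{i^-}$ for all $i$. So its exponents lie in the monoid generated by the $u_i$.

The indices $i^+,i^-$ span a subdiagram of type $A_2$. Its one outgoing wall is
\[
\big(v_i^\perp\cap\{x:x\cdot v_{i^+}\le0\},\ 1+z^{u_i},\ v_i\big),
\]
and $\theta$ lies in the relative interior of this wall. So $\fD'$ agrees with $\fD$ in degree one. By (F2), Lemma \ref{lem:compare} applies and gives $F^\fD_{m,p}\le F^{\fD'}_{m,p}$.

Take finitely many broken lines for $\fD'$ ending at $p$. For small generic $\epsilon>0$, the map $x\mapsto\theta+\epsilon x$ turns them into broken lines for $\widetilde\fD$ ending at $\theta+\epsilon p$. Since $y_i=y_{i^+}y_{i^-}$, Corollary \ref{cor:uniform} for $\widetilde\fD$ gives $F^{\fD'}_{m,p}(s_0^2,\dots,s_0^2)\le e^{C|m|}$. The same bound then holds for $\fD$.
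\end{proof}

\section{The scattering manifold and the proof of the Analytic Basis Theorem}\label{sec:basis}

Let $\fD$ be any convergent diagram, with $s_0$ and $C$ as in Corollary \ref{cor:uniform}. Write
\[
X_p=(\vt_{e_1,p},\dots,\vt_{e_d,p}).
\]

\subsection{Wall-crossing and expansions near infinity}

\begin{lem}\label{lem:tau}
After shrinking $s_0$, there is $0<s_1<s_0$ such that the following hold for all generic $p,p'$. The map $X_p$ is an open embedding on $\Delta_{s_0}$. The automorphism $E_{p,p'}$ is the pullback by an open embedding
\[
\tau_{p,p'}:\Delta_{s_1}\to\Delta_{s_0},\qquad z\mapsto z\cdot h(y),
\]
where $h$ is a $T$-valued holomorphic function on the polydisc $\{|y_i|<s_1\}$ with $|\Log h|\le1$. In particular, $\vt_{m,p'}=\vt_{m,p}\circ\tau_{p,p'}$.
\end{lem}

\begin{proof}
We have $X_p(z)=z\cdot g_p(y)$, where $g_p(0)=1$ and the $g_p$ are uniformly bounded on a fixed polydisc. The induced maps $y_i\mapsto y_i\,g_p(y)^{u_i}$ are tangent to the identity. By the inverse function theorem they have inverses $\psi_p$, with domains and bounds independent of $p$. Then $X_p^{-1}(z)=z\cdot g_p(\psi_p(y))^{-1}$.

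Put $\tau_{p,p'}=X_p^{-1}\circ X_{p'}$. Its Taylor expansion is the only formal substitution $z\mapsto z\cdot h(y)$ that takes $X_p$ to $X_{p'}$, so it equals $E_{p,p'}$.
\end{proof}

\begin{lem}\label{lem:deep}
There is $s_2>0$ with the following property. Fix a generic $p$ and let $f$ be holomorphic on $\Delta_{s_0}$. Then the limits
\begin{equation}\label{eq:coeff}
c_n(f)=\lim_{p'\to n}[z^n](f\circ\tau_{p,p'})
\end{equation}
exist, they depend continuously on $f$, and $f=\sum c_n(f)\vt_{n,p}$ on $\Delta_{s_2}$. Moreover $c_n(\vt_{m,p})=\delta_{mn}$.
\end{lem}

\begin{proof}
Expand formally $z^m=\sum_{u\in\sC}b_{m,u}\vt_{m+u,p}$. Apply $E_{p,p'}$ with $p'$ near $m+u$. By \eqref{eq:dual}, $b_{m,u}=[z^u]h^m$, so $|b_{m,u}|\le e^{|m|}s_1^{-\deg u}$. If $s_2$ is small enough, then every $\rho\in\Log\Delta_{s_2}$ satisfies
\[
\sum_u|b_{m,u}|\,e^{(m+u)\cdot\rho+C|m+u|}\le2^re^{m\cdot\rho+(C+1)|m|}.
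\]
We may also assume that the closed ball of radius $C+2$ about each such $\rho$ lies in $\Log\Delta_{s_0}$.

Write $f=\sum a_mz^m$. Cauchy's inequalities over this ball give $\sum|a_m|e^{m\cdot\rho+(C+1)|m|}<\infty$. So the numbers $c_n=\sum_ma_mb_{m,n-m}$ satisfy $\sum|c_n|e^{n\cdot\rho+C|n|}<\infty$.

For every $p'$ we have $\vt_{n,p'}(e^\rho)\le e^{n\cdot\rho+C|n|}$. We may therefore rearrange to get $f\circ\tau_{p,p'}=\sum c_n\vt_{n,p'}$ on $\Delta_{s_2}$. Now \eqref{eq:coeff} follows from \eqref{eq:dual} by dominated convergence. It gives
\[
|c_n(f)|\le e^{-n\cdot\rho}\max\{|f(z)|:|\Log z-\rho|\le1\},
\]
which proves continuity. The last assertion is \eqref{eq:dual}.
\end{proof}

\subsection{The scattering manifold}\label{sub:V}

For generic $p$, let $D_p\subset N_\R$ be the interior of the set of $\rho$ such that all the $\vt_{m,p}$ converge at $e^\rho$. It is convex. Put $U_p=\Log^{-1}(D_p)$, and let $U_p^\circ\subset U_p$ be the set where the differentials $d\vt_{m,p}$ have rank $d$. This set contains $\Delta_{s_0}$. It is the complement of a proper analytic subset of $U_p$, so it is connected.

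Declare $z\in U_p^\circ$ and $z'\in U_{p'}^\circ$ equivalent if some germ of a biholomorphism $\tau$ has $\tau(z')=z$ and $\vt_{m,p'}=\vt_{m,p}\circ\tau$ for all $m$. The \textbf{scattering manifold} is
\[
V=\Big(\bigsqcup_pU_p^\circ\Big)\Big/\sim.
\]

\begin{lem}\label{lem:V}
$V$ is a connected Hausdorff complex manifold. Each map $U_p^\circ\to V$ is a local biholomorphism, and each $\vt_m$ is a holomorphic function on $V$.
\end{lem}

\begin{proof}
The relation is open, by the identity theorem. It does not identify nearby points of one chart, since theta functions give local coordinates. So the charts give $V$ a complex structure. Any two charts overlap by Lemma \ref{lem:tau}, so $V$ is connected.

To see that $V$ is Hausdorff, suppose that $z_j\sim z_j'$, with $z_j\to z$ in $U_p^\circ$ and $z'_j\to z'$ in $U^\circ_{p'}$. Choose $d$ theta functions giving coordinates $X$ at $z$, and write $\vt_{m,p}=\Phi_m(X)$ on a fixed neighbourhood of $z$. Let $X'$ be the same $d$ functions in the chart $p'$. The identities $\vt_{m,p'}=\Phi_m(X')$ hold near $z_j'$ for large $j$, hence near $z'$. So $X'$ has rank $d$ at $z'$, and $\tau=X^{-1}\circ X'$ shows that $z\sim z'$.
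\end{proof}

A \textbf{compatible family} is a collection of holomorphic functions $f_p$ on $U_p^\circ$ with $f_{p'}=f_p\circ\tau_{p,p'}$ on $\Delta_{s_1}$. Every holomorphic function on $V$ gives one.

\subsection{Two estimates}

For $\rho\in D_p$, let $\ell_{p,\rho}$ be the length function of the weight $m\mapsto\vt_{m,p}(e^\rho)$.

\begin{lem}\label{lem:room}
For each $\rho_0\in D_p$ there are a weight $w$ and an $\epsilon>0$ such that $\ell_w(m)\ge\ell_{p,\rho_0}(m)+3\epsilon|m|$ for all $m$.
\end{lem}

\begin{proof}
Fix a unit vector $m\in M_\R$. The function $\rho\mapsto\ell_{p,\rho}(m)$ on $D_p$ is a limit of convex functions, so it is convex. On $\Log\Delta_{s_0}$ it lies between $m\cdot\rho$ and $m\cdot\rho+C$, so it is not constant. A nonconstant convex function on an open convex set has no maximum. Hence $\ell_{p,\rho}(m)>\ell_{p,\rho_0}(m)$ for some $\rho\in D_p$.

By compactness of the unit sphere, finitely many $\rho$ serve for all $m$. Let $w$ be the sum of their weights. Its length function is the maximum of theirs.
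\end{proof}

There are uncountably many charts. The next lemma shows that a compatible family is nevertheless bounded uniformly across them.

\begin{lem}\label{lem:bounded}
Let $(f_p)$ be a compatible family and $w$ a weight. Let $\eta\in N_\R$ satisfy $u_i\cdot\eta>0$ for all $i$. For $w$-regular $p$, put $\rho_p=\nabla\ell_w(p)$. Then $f_p$ is holomorphic on $\Delta(\rho_p)$, and $|f_p|$ is bounded on $\Log^{-1}(\rho_p-\eta)$ by a constant independent of $p$.
\end{lem}

\begin{proof}
Propositions \ref{prop:key} and \ref{prop:immersion} give $\Delta(\rho_p)\subset U_p^\circ$. This is the first assertion.

Suppose that $|f_{p_j}(z_j)|\to\infty$ with $\Log z_j=\rho_{p_j}-\eta$. Passing to a subsequence, we may assume that $\rho_{p_j}\to\rho$ and $z_j\to z_\infty$. The domain $\Delta'=\Delta(\rho-\eta/2)$ contains $z_\infty$, and it lies in $\Delta(\rho_{p_j})$ for large $j$.

By Proposition \ref{prop:key}, the series $F_{e_i,p_j}$ are uniformly bounded on the polydisc in $y$ corresponding to $\Delta'$. By Montel's theorem we may assume that $X_{p_j}\to X$ locally uniformly on $\Delta'$, where $X(z)=z\cdot g(y)$ and $g(0)=1$. The critical set $Z$ of $X$ is therefore a proper analytic subset of $\Delta'$.

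Choose a small closed disc in a complex line of $\C^d$, centred at $z_\infty$, whose boundary misses $Z$. Choose a connected open set $G\Subset\Delta'\setminus Z$ that contains this boundary and meets $\Delta_{s_1}$. Let $G'$ be a compact neighbourhood of $\overline G$ in $\Delta'\setminus Z$.

For $i$ and $j$ large, the inverse function theorem gives a holomorphic map $\tau:G\to G'$, close to the identity, with $X_{p_i}\circ\tau=X_{p_j}$. On a small ball in $G\cap\Delta_{s_1}$ it equals $\tau_{p_i,p_j}$, because $X_{p_i}$ is injective on $\Delta_{s_0}$. So $f_{p_j}=f_{p_i}\circ\tau$ on that ball, and hence on $G$.

Fix one such $i$. Then $|f_{p_j}|\le\max_{G'}|f_{p_i}|$ on $G$ for all large $j$. For large $j$, the translate of our disc centred at $z_j$ lies in $\Delta'$ and has its boundary in $G$. The maximum principle now bounds $|f_{p_j}(z_j)|$, a contradiction.
\end{proof}

\subsection{Proof of the Analytic Basis Theorem}

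\begin{thm}[Analytic basis]\label{thm:basis}
Let $\fD$ be a convergent diagram. The following three spaces coincide:
\begin{enumerate}
\item the holomorphic functions on $V$;
\item the compatible families;
\item the series $\sum c_m\vt_m$ with $\sum|c_m|\vt_{m,p}(e^\rho)<\infty$ for all generic $p$ and all $\rho\in D_p$.
\end{enumerate}
These series converge absolutely and locally uniformly on $V$, and their coefficients are given by the continuous functionals \eqref{eq:coeff}. In particular, the theta functions form a Schauder basis of $\sO(V)$. The form $\Omega$ descends to a nowhere vanishing holomorphic volume form on $V$.
\end{thm}

\begin{proof}
A compact subset of $D_p$ lies in the convex hull of finitely many points of $D_p$, and $\rho\mapsto\vt_{m,p}(e^\rho)$ is convex. So a series as in (3) converges normally on compact subsets of each $U_p$, and it defines a holomorphic function on $V$. Such a function gives a compatible family.

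Now let $(f_p)$ be a compatible family. By Lemma \ref{lem:deep}, the limits $c_n=\lim_{p\to n}[z^n]f_p$ exist, and $f_p=\sum c_n\vt_{n,p}$ on $\Delta_{s_2}$ for every $p$.

Fix a generic $p_0$ and $\rho_0\in D_{p_0}$. Take $w$ and $\epsilon$ from Lemma \ref{lem:room}, and take $\eta$ as in Lemma \ref{lem:bounded} with $|\eta|\le\epsilon$. For $w$-regular $p$, the Laurent expansion of $f_p$ is valid on all of $\Delta(\rho_p)$. Cauchy's inequality and Lemma \ref{lem:bounded} give
\[
\big|[z^n]f_p\big|\le C'e^{-n\cdot(\rho_p-\eta)},
\]
with $C'$ independent of $n$ and $p$. Let $p\to n$ through $w$-regular points. Then $n\cdot\rho_p\to\ell_w(n)$, so
\[
|c_n|\le C'e^{-\ell_w(n)+\epsilon|n|}\le C'e^{-\ell_{p_0,\rho_0}(n)-2\epsilon|n|}.
\]
By Lemma \ref{lem:length}, $\sum|c_n|\vt_{n,p_0}(e^{\rho_0})<\infty$. So the series is as in (3). Its sum agrees with $f_p$ on $\Delta_{s_2}$, and hence on the connected set $U_p^\circ$.

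The functionals \eqref{eq:coeff} are continuous and dual to the theta functions. So locally uniformly convergent expansions are unique.

Finally, the maps $\tau_{p,p'}$ preserve $\Omega$. So for any $m_1,\dots,m_d$, the quotients $(d\vt_{m_1,p}\wedge\dots\wedge d\vt_{m_d,p})/\Omega$ form a compatible family, and they define a function $J$ on $V$. At any point of $V$ we can choose the $m_i$ with $J\ne0$. Near that point, the forms $\Omega$ from all charts equal $J^{-1}d\vt_{m_1}\wedge\dots\wedge d\vt_{m_d}$.
\end{proof}

Corollary \ref{cor:pos} follows from \eqref{eq:coeff} and the positivity of the $\vt_{m,p}$.

\subsection{Cluster varieties}

Let $U$ be as in Theorem \ref{thm:main}. Its seed datum has $v_i=e_i^*$ for $i\le r$, and its initial cluster variables are the $z^{e_i}$. The diagram is convergent by Proposition \ref{prop:conv}.

Write $+$ for a basepoint in the positive chamber $C^+=\{m:m\cdot v_i\ge0\text{ for all }i\}$, so that $D=\{e^\rho:\rho\in D_+\}$. By \eqref{eq:submult}, $D_+$ is determined by the series $\vt_{-e_i,+}$ with $i\le r$. We use two facts from \cite[\S\S3--4]{GHKK}.
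\begin{itemize}
\item If $p$ lies in a chamber of the cluster complex, its chart is the corresponding cluster torus, and $\vt_{m,p}=z^m$ for $m$ in that chamber.
\item Mutating the seed relabels $m$ and $p$ by a piecewise linear map. It changes the series at each basepoint only by a monomial change of coordinates \cite[Prop.~3.6]{GHKK}.
\end{itemize}

\begin{prop}\label{prop:cluster}
\leavevmode
\begin{enumerate}
\item $V$ does not depend on the seed. For $p$ in the cluster complex, $U_p$ is an open subset of $V$.
\item The variables of any cluster define a local biholomorphism from their non-vanishing locus in $V$ to the cluster torus.
\item For each generic $p$ there is a map $\phi:D_p\to D_+$ with $\vt_{m,p}(e^\rho)=\vt_{m,+}(e^{\phi(\rho)})$ for all $m$.
\item $D$ does not depend on the seed, and every mutable cluster variable has a zero on $V$.
\end{enumerate}
\end{prop}

\begin{proof}
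The definition of $V$ uses only the collection of Laurent series $\vt_{m,p}$, so it is unchanged by mutation. In a cluster chart, the coordinates are themselves theta functions. This proves (1).

The identity $\bigwedge_id\log\vt_{e_i}=\Omega$ holds in the initial chart, and hence on all of $V$. This proves (2) for the initial cluster, and so for every cluster.

For (3), define $\phi$ by $e_i\cdot\phi(\rho)=\log\vt_{e_i,p}(e^\rho)$. For $m,m'\in C^+$ we have $\vt_m\vt_{m'}=\vt_{m+m'}$. So $\ell_{p,\rho}$ is linear on $C^+$, with gradient $\phi(\rho)$. By Proposition \ref{prop:key}, all the $\vt_{m,+}$ converge at $e^{\phi(\rho)}$. The identity for $\Omega$ shows that $\phi$ has Jacobian $1$, so $\phi$ is open and $\phi(D_p)\subset D_+$. The two sides of the required equation are then real analytic on the connected set $D_p$. They agree near infinity by Lemma \ref{lem:tau}, so they agree everywhere.

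Applying (3) to two cluster charts, in both directions, shows that $D$ does not depend on the seed. In particular, $D$ contains points where $y_k$ is small. Using the seed mutated at $k$, it also contains points where $y_k$ is large. By convexity it contains a point with $y_k=1$. So $U_+$ contains a point with $y_k=-1$, and there the variable obtained by mutation at $k$ vanishes. Every mutable cluster variable arises in this way from some seed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $D$ is nonempty by Proposition \ref{prop:conv} and Corollary \ref{cor:uniform}. Part (1) is Lemma \ref{lem:length} and Theorem \ref{thm:indep} for the weight $m\mapsto\vt_m(\xi)$. Part (2) follows from Lemma \ref{lem:V}, Theorem \ref{thm:basis}, and parts (1) and (3) of Proposition \ref{prop:cluster}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
Here $D_+=N_\R$, and $e^{m\cdot\rho}\le\vt_{m,+}(e^\rho)\le e^{C_\rho|m|}$. So the convergence condition of Theorem \ref{thm:main}(2) says that $|c_m|^{1/|m|}\to0$.

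The torus $T$ is a dense Zariski open subset of the irreducible variety $Y=\Spec A$. By Noether normalization and the maximum principle, every compact subset of $Y$ lies in the polynomial hull of a compact subset of $T$. So these series converge locally uniformly on all of $Y$.

Conversely, the theta functions define a holomorphic map $V\to Y$. The pullback of a holomorphic function $f$ on $Y$ has a theta expansion. This expansion agrees with $f$ on $T$, and hence on $Y$.
\end{proof}

\end{document}
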